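# Orbital instability of single-site breathers in the cubic Klein–Gordon lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Single-site breathers of weakly coupled Klein–Gordon chains are known to be asymptotically stable when the anharmonic part of the potential vanishes to order eight. We prove that for the hard quartic potential they need not even be orbitally stable. Every interval of frequencies above the linear one contains, for all sufficiently weak couplings, an open subinterval on which the breather is spectrally stable but orbitally unstable in the energy space. The instability is triggered by distant breathers of arbitrarily small energy. A combination frequency falls into the phonon band, and the resulting radiation makes the small breathers grow to a fixed size at the expense of the large one.

## 1. Introduction

This paper concerns the discrete Klein–Gordon (dKG) equation
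$$\ddot x_j+x_j+x_j^3=\epsilon(x_{j+1}+x_{j-1}),\qquad j\in\mathbb Z,\tag{1.1}$$
with small coupling $\epsilon>0$. It is equivalent by scaling to the chain coupled through the discrete Laplacian [1]. Its conserved energy
$$H=\sum_j\Big(\tfrac12\dot x_j^2+\tfrac12x_j^2+\tfrac14x_j^4-\epsilon x_jx_{j+1}\Big)$$
gives a global flow on $\ell^2\times\ell^2$.

MacKay and Aubry [2] continued the oscillation of one uncoupled site to a time-periodic, exponentially localized solution, the single-site breather. Its linear stability was established in [3, 4]. Nonlinear stability over long but finite times was proved by Bambusi [5] and, at small amplitude, in [6, 7]. The small-amplitude results rest on the discrete nonlinear Schrödinger (dNLS) approximation, which Pelinovsky, Penati and Paleari justified in [1].

Stability for all times is a different problem, because (1.1) lacks the conserved mass of the dNLS equation. Dispersion suggests that perturbations escape to infinity. Bambusi [8] proved asymptotic stability in the energy space when the anharmonic potential is $O(x^8)$, and named this hypothesis as the main limitation of his theorem.

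We show that the conclusion is false for (1.1). Place a small breather of frequency $\nu$ at a large distance from a single-site breather of frequency $\omega_1$, and suppose that $k\omega_1-m\nu$ lies in the phonon band. For each unit of action radiated, the large breather loses $k$ units and the small one gains $m$ units. The rate is exponentially small in the distance. Nevertheless, the process continues until the small breather reaches a size that does not depend on its initial size.

Several ingredients have predecessors.

- Radiation at combination frequencies as an obstruction to quasi-periodic localized motion goes back to Sigal [9] and Flach [10]. The nonlinear Fermi golden rule was developed in [9, 11].
- Growth and decay of dNLS breathers under small perturbations were studied asymptotically in [12, 13].
- A nonlinear instability of multi-site breathers, due to internal modes of negative Krein signature, was found in [14]. The breathers in our theorem have no internal modes.
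- The internal mode of a broad dNLS soliton and the instability of the bond-centered soliton are discussed in [15, 16]. We prove the versions needed for (1.1).
- Our treatment of the far field follows the idea of modified wave operators [17].

Section 2 states the theorem and describes the two families of breathers. Section 3 gives linear estimates for a pair with frozen frequencies. Section 4 constructs an approximate solution, and Section 5 corrects it to an exact one. Section 6 discusses consequences and limitations.

## 2. The instability theorem and the two families of breathers

### 2.1. Main result

The substitution $x_j\mapsto(-1)^jx_j$ turns (1.1) into
$$\ddot x+\mathcal Lx+x^3=0,\qquad(\mathcal Lx)_j=x_j+\epsilon(x_{j+1}+x_{j-1}).\tag{2.1}$$
Bold letters denote phase-space vectors, such as $\mathbf x=(x,\dot x)$.

Fix coprime odd integers $n>k\ge1$ and put $m=n-1$. For $\omega_1$ near $n/k$, the equation $\ddot x+x+x^3=0$ has an even solution $\phi(\omega_1t)=\sum_{q\text{ odd}}\phi_qe^{iq\omega_1t}$. It is a Jacobi cn function, so all $\phi_q$ are positive, and its action has positive derivative in $\omega_1$. The implicit function theorem [2] gives the single-site breather $B(\omega_1t;\omega_1)$. It is analytic in its arguments, even in time and in $j$, has only odd harmonics, and satisfies
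$$B_0=\phi+O(\epsilon),\qquad B_j=O((C\epsilon)^{|j|}).$$

**Theorem 1.** *Let $\Theta_0\subset(0,1)$ be compact. There is $\epsilon_0>0$ such that, for every $\epsilon\in(0,\epsilon_0)$ and every*
$$\omega_*=\frac nk+\frac\epsilon k\,(n-1-\vartheta),\qquad\vartheta\in\Theta_0,$$
*there is $d>0$ with the following property. For every $\delta>0$ there are a solution $x$ of (2.1) and a time $T>0$ such that*
$$\inf_\theta\|\mathbf x(0)-\mathbf B(\theta;\omega_*)\|_{\ell^2}<\delta,\qquad\inf_{\theta,\omega_1}\|x(T)-B(\theta;\omega_1)\|_{\ell^\infty}\ge d.$$
*More precisely, $x(T)$ is within $\delta$ in $\ell^\infty$ of a sum of three breathers. One is a single-site breather of frequency at most $\omega_*-d$. The other two have amplitude at least $2d$ and are centered at $\pm N$, where $N>1/\delta$.*

**Remark 1.** These breathers are spectrally stable. At $\epsilon=0$ the phonon multipliers $e^{\pm2\pi ik/n}$ differ from each other and from $1$, so the Krein signature argument of [3, 4] applies.

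**Remark 2.** The ratios $n/k$ are dense in $(1,\infty)$, which gives the statement in the abstract.

We work with even sequences, that is, on $j\ge0$ with $x_{-1}=x_1$. The site $0$ has weight $1/2$ in all sums. Brackets $\langle\cdot\rangle$ denote averages over angles. The action $I_1=\omega_1\sum_j\langle(\partial_\theta B_j)^2\rangle$ satisfies $I_1'>0$, uniformly for small $\epsilon$.

### 2.2. Linearization at the single-site breather

The dispersion relation is $\Omega(\xi)=\sqrt{1+2\epsilon\cos\xi}$. The *band* is $\pm[\Omega_-,\Omega_+]$, where $\Omega_\pm=\sqrt{1\pm2\epsilon}$. Let $\zeta(\tau)$ be the root of
$$\epsilon(\zeta+\zeta^{-1})=\tau^2-1$$
with $|\zeta|<1$ for $\operatorname{Im}\tau<0$, extended continuously to real $\tau$. Then $\zeta(\Omega(\xi))=e^{i\xi}$ for $0<\xi<\pi$, which is a wave moving to the right with speed $\epsilon\sin\xi/\Omega(\xi)$. The corresponding Dirichlet Green function of $\mathcal L-\tau^2$ on $j\ge1$ satisfies
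$$|G^D(j,j')|\le\epsilon^{-1}\min(j,j').\tag{2.2}$$

The linearization at a breather of frequency $\omega_1$ acts on series with frequencies in a *class* $\tau+2\omega_1\mathbb Z$. Homogeneous solutions of this form are called Floquet solutions.

**Lemma 1.** *Let $\epsilon$ be small.*

*(a) For $\tau$ in a fixed neighborhood of $1$, the equation $(\partial_t^2+\mathcal L+3B^2)y=h$ in the class of $\tau$ reduces to*
$$(\mathcal L-\tau^2)u+\mathsf Ku=h'\quad(j\ge1),\qquad u_0:=0,$$
*where $u$ is the coefficient of $e^{i\tau t}$. Here $\|h'\|\le C\|h\|$ and $\mathsf K(j,j')=O(\epsilon^2e^{-j-j'})$. The kernel is real and symmetric for real $\tau$. The remaining components are recovered from $h$ and $e^{-j}u_j$ by kernels of size $O(e^{-|j-j'|})$.*

*(b) Every $\ell^2$ Floquet solution with real frequencies is a multiple of $\partial_\theta B$.*

**Proof.** At $\epsilon=0$ the block of the remaining unknowns is invertible. Indeed, the Hill equation at site $0$ has only the half-period multiplier $-1$, and the other frequencies in the class stay away from $\pm1$. The block remains invertible for small $\epsilon$, also with exponential weights. It is coupled to $u$ by terms $O(\epsilon e^{-j})$, so the Schur complement gives (a).

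The half-period monodromy has spectrum of total multiplicity two near $-1$, accounted for by $\partial_\theta\mathbf B$ and $\partial_{\omega_1}\mathbf B$. The rest of its spectrum corresponds to the classes in (a) and their conjugates. There an $\ell^2$ solution satisfies $u=-G^D\mathsf Ku$, and so vanishes by (2.2). ∎

For $|\zeta(\tau)|\ge1/2$, a Neumann series gives a unique homogeneous solution in (a) with $u_1=1$. We call it the *regular solution*.

### 2.3. Small bond-centered breathers

In this subsection $j\in\mathbb Z+\frac12$ and
$$\nu^2=1+2\epsilon\cosh\mu,\qquad X=\mu j,\qquad Q=\operatorname{sech}X,\qquad Q_2=4Q^3-3Q.$$
Put $L_+=1-\partial_X^2-6Q^2$ and $L_-=1-\partial_X^2-2Q^2$. Let $\mathcal K_\sigma$ act on the $q$th harmonic, $q$ odd, as $(q\nu+\sigma)^2-\mathcal L$. A breather $S(\nu t)$ solves $\mathcal K_0S=S^3$.

We identify sequences with step functions of $X$. On $q=\pm1$, the operator $\epsilon\mu^2\mathcal K_0^{-1}$ has kernel $\frac{\mu}{2\sinh\mu}e^{-|X-X'|}$. On the other harmonics it is $O(\epsilon\mu^2q^{-2})$. Because of these explicit kernels and their analogues for $\sigma\ne0$, the integral operators below converge in norm as $\mu\to0$.

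**Lemma 2.** *For small $\mu>0$ there is an analytic family of breathers $S=\sum_{q\text{ odd}}S_q(j)e^{iq\theta}$, even in $j$ and $\theta$, with*
$$S=\sqrt{2\epsilon/3}\,\mu\Big[2\big(Q+\tfrac{\mu^2}{12}Q_2\big)\cos\theta+O\big((\epsilon\mu^2+\mu^4)e^{-|X|}\big)\Big].\tag{2.3}$$
*It has the following properties.*

*(a) $S_1(j)=s_0e^{-\mu|j|}+O(e^{-3\mu|j|})$ with $s_0>0$. For fixed $M$ and small $\mu$, $S_q(j)=O(e^{-\min(|q|,M)\mu|j|})$, with rapid decay in $q$.*

*(b) The action $I_2=\nu\sum_j\langle(\partial_\theta S)^2\rangle$ satisfies $dI_2/d\mu=\frac83\epsilon\nu(1+o(1))$.*

*(c) The form $\mathcal K_0-3S^2$ takes a negative value on a function odd in $j$.*

**Proof.** Write $S=\sqrt{2\epsilon/3}\,\mu\,\mathsf s$, so that
$$\mathsf s=\mathcal M(\mathsf s):=\tfrac23\epsilon\mu^2\mathcal K_0^{-1}\mathsf s^3.$$
Use the norm $\sum_q\sup_j e^{|X|}|\mathsf s_q|$. The derivative of $\mathcal M$ at $2Q\cos\theta$ tends to an operator with the nonzero spectrum of $(1-\partial_X^2)^{-1}6Q^2$. On even functions this spectrum is $6/(r(r+1))$, $r=1,3,5,\dots$, that is, $3,\frac12,\frac15,\dots$. Since $L_+Q_2=Q''''-Q$, the implicit function theorem gives (2.3).

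The integral equation gives the asymptotics of $S_1$. The Green functions with $|q|\ge3$ decay at a rate independent of $\mu$. Hence the second bound in (a), if known with an odd number $r$ in place of $M$, follows with $r+2$. Differentiating the equation in $\nu$ and using $\int QL_+^{-1}Q=-\frac12$ gives (b).

For (c), we first show that all spatial Fourier transforms $\hat S_q$ are nonnegative on $(-\pi,\pi)$. Consider the cone of sequences whose transforms are even, nonnegative and nonincreasing on $(0,\pi)$.

Transforms on $\mathbb Z+\frac12$ are $2\pi$-antiperiodic. The transform of a product is therefore a positive multiple of $g(\xi)-g(2\pi-\xi)$ on $(0,\pi)$, where $g$ is the convolution on $\mathbb R$ of the two transforms restricted to $(-\pi,\pi)$. Since $g$ is even and nonincreasing on $(0,\infty)$, products preserve the cone. So does multiplication by $(q^2\nu^2-1-2\epsilon\cos\xi)^{-1}$. The cone contains $\operatorname{sech}\mu j$, whose transform is a positive multiple of a cn function with quarter period $\pi$.

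Now use the Petviashvili iteration (cf. [18])
$$u\mapsto\mathcal M(u)\,\big(\mathsf s_1(\tfrac12)/u_1(\tfrac12)\big)^3.$$
Its derivative at $\mathsf s$ has the spectrum of $\mathcal M'(\mathsf s)$ with $3$ replaced by $0$. It therefore attracts a ball whose radius is independent of $\mu$. Starting from $2Q\cos\theta$, we obtain $\hat S_q\ge0$.

Let $S^y$ have transforms $e^{-iy\xi}\hat S_q(\xi)$ on $(-\pi,\pi)$. The quadratic form of $\mathcal K_0$ at $S^y$ is independent of $y$. By Poisson summation,
$$\sum_j\langle(S^y)^4\rangle=c_0-c_1\cos2\pi y.$$
Here $c_1$ is a positive multiple of
$$\sum_{q_1+\dots+q_4=0}\ \int_{\xi_1+\dots+\xi_4=2\pi,\ |\xi_i|<\pi}\ \prod_i\hat S_{q_i}(\xi_i),$$
which is positive because $\hat S_1$ is analytic and nonzero. Thus $\sum_j\langle\frac12u\mathcal K_0u-\frac14u^4\rangle$ has negative second derivative along $u=S^y$ at the critical point $y=0$. The tangent vector is odd in $j$. ∎

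**Lemma 3.** *For small $\epsilon$ and $\mu$, the linearization at $S$ has the following properties.*

*(a) Let $\tau$ be in or sufficiently near the band. Invert the free operator by summation from $+\infty$ on the component $\tau$, and by decaying Green functions on the rest of the class. The resulting integral equation is uniquely solvable among functions $O(e^{\mu|j|})$. In particular, there is a Jost solution asymptotic to $e^{i\tau t}\zeta^j$ at $+\infty$.*

*(b) At the band edges the Jost solution grows linearly at $-\infty$.*

*(c) In real classes disjoint from the band, the $\ell^2$ Floquet solutions are the multiples of $\partial_\theta S$, of one mode $e^{i\sigma_et}E(\nu t)$, and of its conjugate. Here*
$$(\nu+\sigma_e)^2=1+2\epsilon\cosh\mu_e,\qquad\mu_e=\mu^3\big(\tfrac19+O(\epsilon)+o(1)\big).$$
*Moreover, $E_1(j)\sim e_0e^{-\mu_e|j|}$ with $e_0\ne0$, and $\sum_q(q\nu+\sigma_e)\|E_q\|^2>0$.*

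**Proof.** By conjugation we may take $\tau=\nu+\sigma\in[0,\nu]$. The potential has $\ell^1$ norm $O(\epsilon\mu)$. If $|\zeta^2-1|\ge\Xi\mu$ with $\Xi$ large, a Neumann series gives (a) and excludes eigenfunctions.

Near the lower edge put $\zeta=-e^{-\mu p}$. The limiting equation is $u''=(p^2+4Q^2)u$. Its Volterra equation is solvable, and it has neither eigenvalues nor a threshold resonance. These properties persist for small $\mu$.

Near the upper edge put $\zeta=e^{-\mu p}$, with $p$ imaginary and bounded or $p\in[0,1]$. The harmonics $q=\pm1$ satisfy in the limit
$$(p^2-\partial_X^2)u=Q^2(4u+2v),\qquad(\tilde p^2-\partial_X^2)v=Q^2(2u+4v),\qquad\tilde p^2=2-p^2.\tag{2.4}$$
This system has the explicit solutions [19]
$$e^{-pX}\big((p+\tanh X)^2,-Q^2\big),\qquad e^{-\tilde pX}\big(-Q^2,(\tilde p+\tanh X)^2\big).$$
A null vector of the limiting equation in (a) would be a multiple of the second solution. That solution grows like $e^{\tilde p|X|}$ at $-\infty$ when $\tilde p>1$, so (a) holds for $\operatorname{Re}p\le\frac14$. The same formulas exclude eigenvalues on compact subsets of $0<p<1$.

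*The neighborhood of $p=1$.* In each spatial parity, the self-adjoint operator $1-3S\mathcal K_\sigma^{-1}S$ has exactly one small eigenvalue. It is even and analytic in $\sigma/(\epsilon\mu^2)$, and it converges together with its derivatives as $\mu\to0$.

For even functions this eigenvalue vanishes at $\sigma=0$. Its limiting second derivative has the sign of $-\int QL_+^{-1}Q>0$, so there is no other zero nearby. For odd functions it is negative at $\sigma=0$ by Lemma 2(c). Its limiting second derivative has the sign of $-\int Q'L_-^{-1}Q'<0$, so there is no real zero nearby.

*The neighborhood of $p=0$.* Write the first component of the Jost solution at $-\infty$ as $c_1\cosh pX+c_2p^{-1}\sinh pX$. Eigenvalues are the positive zeros of $\mathcal E=pc_1-c_2$. In the limit $\mathcal E=2p(1-p)^2/(1+p)^2$, so $\mathcal E$ has exactly one zero near $0$.

At $p=0$ we seek an even solution $(u_0,v_0)+\frac{\mu^2}{12}(u_2,v_2)$, where $(u_0,v_0)=(1-Q^2,-Q^2)$. By (2.3), $(u_2,v_2)$ must solve (2.4) with the additional source
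$$(u_0'''',\,v_0''''-2v_0)+4QQ_2(2u_0+v_0,\,u_0+2v_0).$$
By (a) and symmetrization, there is an even solution with $v_2$ decaying and $u_2\sim-\varkappa|X|$. Pairing with $(u_0,v_0)$ gives
$$2\varkappa=2\int\big((Q^2)''\big)^2-2\int Q^4+8\int QQ_2(1-3Q^2+3Q^4)=\tfrac{128}{21}-\tfrac83-\tfrac{16}{21}=\tfrac83.$$
By (a), an exact lattice solution differs from this approximation by $O(\epsilon\mu^2+\mu^4)$.

To obtain the Jost solution, we cancel the slope at $+\infty$ by adding a small multiple of a linearly growing solution. In the limit that solution has equal slopes at the two ends. Hence
$$\mathcal E(0)=-\tfrac29\mu^2+O(\epsilon\mu^2)+o(\mu^2).$$
This proves (b) and locates the zero $p=\mu_e/\mu$. The long tail of $E_1$ dominates the last sum in (c), which is therefore positive. ∎

## 3. Estimates for two breathers with frozen frequencies

### 3.1. Constants and notation

An integer $K\ge20$, depending only on $n,k,\Theta_0$, is fixed in Section 4.4. Put
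$$M_0=K+10,\qquad M=3mM_0,\qquad\beta=\frac1{100m}.$$
We choose, in this order, a small $\epsilon$, a small $\mu_0$, an arbitrary $\mu_1\in(0,\mu_0/2)$, and a large $N\in\mathbb N+\frac12$. It is essential that $\mu_0$ does not depend on $\mu_1$.

The frequencies $\omega=(\omega_1,\nu)$ range over
$$|\omega_1-\omega_*|\le C_1\epsilon\mu_0,\qquad\mu_1/2\le\mu\le2\mu_0,$$
where $C_1=C_1(n,k)$ is large.

Unless stated otherwise, constants may depend on everything except $N$. Both $f\lesssim g$ and $f=\tilde O(g)$ mean $|f|\le N^Cg$. We write $f\asymp g$ if $f/g$ lies between two positive constants. An error is *negligible* if its relative size is $O(e^{-CN})$ with $C$ as large as we please. Set
$$R=\lceil N^4\rceil,\qquad A=e^{-\mu N},\qquad\eta=A^{1-8\beta},\qquad\rho=A^{2m}.$$

From now on $S$ is centered at $N$, and $B,S$ depend on the angles $\theta_1,\theta_2$ respectively. Let
$$V_1=3B^2\mathbf 1_{j\le\beta N},\qquad V_2=3S^2\mathbf 1_{|j-N|\le\beta N},\qquad P_0=\partial_t^2+\mathcal L+V_1+V_2,$$
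with $\dot\theta=\omega$. Write $\mathbf P_0$ for the associated first-order system.

Let $\mathbf Z^0$ be the frame
$$\partial_\theta\mathbf B,\quad\partial_{\omega_1}\mathbf B,\quad\partial_\theta\mathbf S,\quad\partial_\nu\mathbf S,\quad\mathbf E,\quad\bar{\mathbf E},$$
each vector being restricted to the support of its potential. Let $\Pi\mathbf w(t)\in\mathbb C^6$ collect the symplectic products of $\mathbf w$ with this frame. The matrix $\Pi\mathbf Z^0$ is uniformly invertible, by $I_1',I_2'>0$ and Lemma 3(c). Conservation of the symplectic form gives
$$(\partial_t+\mathcal A_0^\top)\Pi\mathbf w=\Pi\mathbf P_0\mathbf w+O(e^{-cN})\|\mathbf w\|_{\ell^2(j\le2N)}.\tag{3.1}$$
The matrix $\mathcal A_0$ consists of two nilpotent Jordan blocks and the eigenvalues $\pm i\sigma_e$.

### 3.2. The basic estimate

**Proposition 1.** *With $L^2(\mathbb R)$ norms in time, $\ell^2$ norms over $0\le j\le R$, and $D_t=-i\partial_t$,*
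$$\|\mathbf w\|\lesssim\|\mathbf P_0\mathbf w\|+\|w_{R+1}-\zeta(D_t)w_R\|+\|\Pi\mathbf w\|.\tag{3.2}$$

**Proof.** Move the boundary defect into the source at site $R$ and eliminate the velocity. It then suffices to bound $w$ in $H^1$ by $h=P_0w$ in $H^{-1}$ and by $\Pi\mathbf w$, assuming $w_{R+1}=\zeta(D_t)w_R$.

Let $\mathcal I$ be a $\gamma_0$-neighborhood of the band, with $\gamma_0$ small and independent of $N$. Outside $\mathcal I$ we have $|\zeta|\le1-c$. So the part of $w$ with these frequencies is bounded, near $j=N/2$ and near $j=R$, by $C\|h\|+e^{-cN}\|w\|$. We cut this part at $N/2$ and extend its two pieces by zero. The errors can be absorbed.

The problem now decomposes into left classes $\tau+2\omega_1\mathbb Z$ and right classes $\tau+2\nu\mathbb Z$. Each class meets $\mathcal I$ at most once. A left and a right class are coupled only through a common frequency in $\mathcal I$.

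On a class avoiding $\mathcal I$, the operator of the isolated breather is Fredholm. Its kernel is given by Lemmas 1 and 3, and $\Pi$ is injective on that kernel. Compactness in $\tau$ and $\omega$ gives a uniform estimate.

Consider next a pair of classes linked by $\tau\in\mathcal I$. Let $y$ be the full unknown and $u$ its component of frequency $\tau$. Apply Lemma 1(a) and subtract $G^Dh'$, which is $\tilde O(\|h\|)$ by (2.2). Then $u$ equals a free solution $u^c$ between the two potentials, and it equals $u^+\zeta^{j-N'}$ to their right, where $N'=N+\frac12$.

By Lemma 3(a), the Cauchy data of $u^c$ at $N'$ are $O(|u^+|)+\tilde O(\|h\|)$. By Lemmas 1(a) and 3(a), it suffices to bound $u^+$ and to bound $u^c$ on $[0,N'+1]$.

Suppose that $\tau$ is in the band and $|\sin\xi|\ge1/N$. Free propagation gives $\|y\|\lesssim|u^+|+\|h\|$. Pairing the equation with $\bar y$ and taking the imaginary part gives $|u^+|^2\lesssim\|h\|\|y\|+\|h\|^2$. Hence $\|y\|\lesssim\|h\|$.

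Otherwise $\tau$ is close to an edge. After staggering if necessary, $\zeta$ is near $1$, and either $\zeta$ is real or $|\xi|N'\le\pi/2$. Solving the free equation from its two end values gives
$$|\nabla u^c|\le C(N^{-1}+\sqrt{\gamma_0})\,(|u_0^c|+|u_{N'}^c|).$$
Lemma 1(a) at the left end and Lemma 3(b) at the right end give
$$|u_0^c|+|u_{N'}^c|+|u^+|\le C(|\nabla u_0^c|+|\nabla u_{N'}^c|)+\tilde O(\|h\|).$$
For small $\gamma_0$ and large $N$ these two inequalities yield the required bound. ∎

### 3.3. Profiles on the two-torus

A *profile* is a series $Y=\sum_lY_l(j)e^{il\cdot\theta}$, $0\le j\le R$, with $l_1+l_2$ odd. Put $J=\lfloor4\beta N\rfloor$. Let $\mathcal X$ consist of the profiles with
$$|l_2|\le M\quad\text{for }j\le J,\qquad|l_1|\le M\quad\text{for }j>J,$$
and let $\mathsf P$ be the projection onto $\mathcal X$. Define
$$l_0=(0,1),\qquad l_*=(k,-m),\qquad\lambda=l_*\cdot\omega=\Omega(\xi).$$

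The only harmonics in $\mathcal X$ with frequency near $\pm1$ are $\pm(l_0+p(k,-n))$, $p\in\mathbb Z$. Their frequencies are
$$\pm\big(1+\epsilon-p\epsilon(1+\vartheta)\big)+O(\epsilon\mu_0+\epsilon^2).$$
Thus only $\pm l_*$ radiate, and $\cos\xi$ is close to $-\vartheta$. The harmonics $\pm l_0$ decay in space at rate $\mu$. All others decay at a rate bounded below independently of $\mu$.

We record the expected size of each harmonic in a weight. Let $\varsigma_j$ decrease linearly from $1$ to $0$ on $[5\beta N,(1-2\beta)N]$. Let $\varsigma_j'$ increase linearly from $0$ to $1$ on $[2\beta N,3\beta N]$. Both are constant elsewhere. Set
$$\mathsf d_j(l)=\min_{p\in\mathbb Z}\big\{m|p|+\varsigma_j\min(|l_2+pm|,M)+M\varsigma'_j\mathbf 1_{l_1\ne pk}\big\}.$$
This function is even and subadditive in $l$, and:

- $\mathsf d_j(l_*)=m$ and $\mathsf d_j(l_0)=\varsigma_j$;
- for $j\le5\beta N$ it is at least $\min(|l_2|,M)$, with equality for $j\le2\beta N$;
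- for $j\ge3\beta N$ it is at least $\min(m\lceil|l_1|/k\rceil,M)$;
- for $j\ge(1-2\beta)N$ it depends only on $l_1$.

Let $|Y|$ be an $\ell^2_jH^s_\theta$ norm, and let $|Y|_*=|\eta^{-\mathsf d}Y|$. Since $|l\cdot\omega|\ge c|l|$ on $\mathcal X$, the operators below are elliptic and their inverses gain two derivatives. We fix a large $s$ and suppress this gain in the notation.

Both norms satisfy the product inequality. By Lemma 2(a), $|B|_*$ and $|S|_*$ are bounded. The parts of $B$ and $S$ outside the supports of $V_1$ and $V_2$, respectively, are $O(e^{-cN})$ in $|\cdot|_*$.

Define
$$\mathcal T_\sigma=(\omega\cdot\partial_\theta+i\sigma)^2+\mathcal L+V_1+V_2,\qquad Y_l(R+1)=\zeta(l\cdot\omega+\sigma)Y_l(R).$$
Let $\Psi_1=(1+2\omega_1\partial_{\omega_1})\partial_\theta B$ and $\Psi_2=(1+2\nu\partial_\nu)\partial_\theta S$, restricted to the supports of $V_1$ and $V_2$.

**Lemma 4.** *(a) Under two linear normalizations of $Y$, the equation $\mathsf P\mathcal T_0Y+F\cdot\Psi=h$ has a unique solution $(Y,F)\in\mathcal X\times\mathbb C^2$. The solution operator is $\tilde O(1)$ in both norms.*

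*(b) Under one normalization, the same holds in the unweighted norm for $\mathsf P(\mathcal T_{\sigma_e}Y+\sigma'\partial_\sigma\mathcal T_{\sigma_e}E)=h$, with unknown $(Y,\sigma')$. Moreover, every $Y\in\mathcal X$ satisfies*
$$|Y|_*\lesssim|\mathsf P\mathcal T_{\sigma_e}Y|_*+\eta^{-1}|Y|.$$

*(c) Suppose that $Y$ contains only $l_2=\pm m$ for $j\le J$ and only $l_1=\mp k$ for $j>J$. Then $|Y|\lesssim|\mathsf P\mathcal T_\sigma Y|$ for $\sigma=0,\sigma_e$.*

**Proof.** Apply (3.2) to $e^{i\sigma t}Y(\theta+\omega t)$ times a slowly varying cutoff, and average over $\theta$. This gives the same estimate for $\mathcal T_\sigma$ on profiles.

Apply that estimate to $Y$ or to $\eta^{-\mathsf d}Y$. The weight commutes with $V_1$ and $V_2$. Its commutator with $\mathcal L$, and the error from the cut at $J$, are supported at distance at least $\beta N-2$ from the potentials. Neither involves $\pm l_*$.

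In that region each harmonic solves a scalar equation with constant coefficients, possibly with a Dirichlet condition at the cut. If $\mu_0$ is small, its Green function decays faster than the weight varies. For $l_0$ at $\sigma=0$ this holds because $(1-8\beta)/(1-7\beta)<1$. The errors are therefore bounded by the source plus an exponentially small multiple of the norm of $Y$. The only exception is $l_0$ at $\sigma=\sigma_e$ in the weighted norm, and its contribution is at most $C\eta^{-1}|Y|$.

It remains to control $\Pi Y$. Its nonzero harmonics have $|l\cdot\omega|\ge c\epsilon\gg|\sigma_e|$, with $c$ independent of $\mu$, so (3.1) controls them. This proves (c).

At $\sigma=0$, (3.1) also controls all but two components of the mean of $\Pi Y$. We normalize those two to zero. The two unused equations bound $F$, since the pairings of $\Psi_i$ with $\partial_\theta B$ and $\partial_\theta S$ are $I_i'+O(e^{-cN})$. At $\sigma=\sigma_e$ one component remains, and the unused equation bounds $\sigma'$ by Lemma 3(c). The operators have index zero, so the estimates give existence. ∎

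For the finitely many harmonics near the band, $\zeta$ is continued analytically. By a Neumann series, Lemma 4 persists for $\omega$ in a complex neighborhood of radius $N^{-C}$. The profiles below are constructed holomorphically there. By Cauchy's estimates, their upper bounds may be differentiated in $\omega$ at the cost of powers of $N$.

## 4. Construction of an approximate solution

### 4.1. The Fermi golden rule

Near the large breather we seek a formal solution $B(\theta_1)+\sum_{q\ge1}z^qY_q(\theta_1)$, where $z=\alpha e^{i\theta_2}$. Take for $Y_1$ the regular solution with $\tau=\nu$. The higher coefficients must satisfy
$$\big[(\omega_1\partial_{\theta_1}+iq\nu)^2+\mathcal L+3B^2\big]Y_q=H_q,\tag{4.1}$$
where $-H_q$ is the coefficient of $z^q$ in $3BY^2+Y^3$ and $Y=\sum z^qY_q$.

For $2\le q<m$ this operator is invertible at $\epsilon=0$, because $n$ divides neither $q$ nor $q\pm1$. It remains invertible for small $\epsilon$, with any fixed exponential weight. By induction, the nonconstant harmonics of $Y_q$ decay exponentially in $j$: their sources contain a factor $B$ or a nonconstant harmonic of an earlier coefficient. Since $m$ is even, $H_m$ has only odd harmonics, and so it decays as well.

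Let $e^{i\lambda t}\varphi(\theta_1)$ be the regular solution with $\tau=\lambda$, and define
$$\mathcal C=\sum_j\langle H_m\,\varphi\,e^{ik\theta_1}\rangle.$$
We also need the linearization of this expansion in the direction $z'=\alpha'e^{i\theta_2+i\sigma t}$, for $\sigma$ near $\sigma_e$. It has the form $\sum z'z^{q-1}Y_q'$, with $Y_1'$ regular. It gives a constant $\mathcal C'$ in the same way, with $\lambda-\sigma$ in place of $\lambda$.

**Lemma 5.** *Uniformly for small $\mu$,*
$$\mathcal C=-\epsilon\,n\,8^{-m/2}\phi_k+O(\epsilon^2),\qquad\mathcal C'=m\,\mathcal C+O(\epsilon^2).$$
*In particular, both are nonzero for small $\epsilon$.*

**Proof.** At order $\epsilon^0$, the expansion at site $1$ is $G(z)=z/(1-z^2/8)$, which solves $(1-(z\partial_z)^2)G+G^3=0$. At site $0$ we have $H_m=O(\epsilon^2)$. At the sites $j\ge2$ the dependence on $\theta_1$ is $O(\epsilon^2)$. Thus only site $1$ contributes to $\mathcal C$ at order $\epsilon$.

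At that site the coefficient of $\epsilon e^{-ik\theta_1}$ is an even polynomial $g(z)$ of degree less than $m$. It satisfies
$$\big(1-(z\partial_z)^2+3G^2\big)(z^{-n}g)=-\phi_kz^{-n}+\mathsf hz^{-1}+O(z),$$
and $\mathcal C=-\epsilon\mathsf h+O(\epsilon^2)$.

Multiply by $zG'(z)$, which is in the kernel of the operator on the left, and take the constant term. The left side gives zero. The coefficient of $z^n$ in $zG'$ is $n8^{-m/2}$, so $\mathsf h=n8^{-m/2}\phi_k$.

The shift $\sigma=O(\epsilon)$ does not affect this order, and linearizing $z^m$ produces the factor $m$. ∎

### 4.2. Slow modulation of the two breathers

Let $a(t)$ and $\psi(t)$ be given, with $\dot\psi=\lambda(t)=\Omega(\xi(t))$. Assign degree $\frac12$ to $a$ and $\bar a$, and degree $0$ to $\lambda$. Let each time derivative add one to the degree.

Equation (2.1) has a unique real formal solution
$$\Upsilon=\sum_{q\text{ odd}}\Upsilon_q(t,j)e^{iq(\psi+\xi j)},\qquad\Upsilon_1(t,0)=a,\tag{4.2}$$
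whose terms of each positive degree are polynomials in $j$. Indeed, the degree-preserving part of the operator is invertible on polynomials for $|q|\ge3$. For $q=\pm1$ it maps the polynomials vanishing at $0$ bijectively onto all polynomials, since $\sin\xi\ne0$.

Every term of $\Upsilon_q$ contains at least $|q|$ factors from $a$, $\bar a$ and their derivatives. We truncate (4.2) after degree $M_0$. We use it with $\psi=l_*\cdot\theta$, $a=a(\omega)$, and with $\partial_t$ replaced by
$$\mathcal D=\omega\cdot\partial_\theta+F(\omega)\cdot\partial_\omega.$$

**Proposition 2.** *There are a real profile $U(\omega)\in\mathcal X$, a real vector field $F(\omega)$ and an amplitude $a(\omega)$ such that $U=B+S+\tilde O(A)$ and*
$$\mathcal D^2U+\mathcal LU+U^3=\tilde O(\rho^{M_0}),\qquad U-\Upsilon=\tilde O(\rho^{M_0})\ \text{ for }R/8\le j\le R+1.\tag{4.3}$$
*Moreover,*
$$F=\Gamma\Big[\Big(-\frac k{I_1'},\frac m{I_2'}\Big)+O(e^{-cN})\Big],\qquad\Gamma=2\epsilon|a|^2\sin\xi\asymp\rho.\tag{4.4}$$

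**Proof.** *Step 1: iteration.* We solve $\mathsf P(\mathcal D^2U+\mathcal LU+U^3)=0$ together with
$$(U-\Upsilon)_l(R+1)=\zeta(l\cdot\omega)(U-\Upsilon)_l(R),\qquad(U-\Upsilon)_{l_*}(R)=0.\tag{4.5}$$
Put $U=\mathsf P(B+S)+Y$, and give $a$ the weight $\eta^{-m}$ in the weighted norm. The principal part of the system is that of Lemma 4(a), and the last condition determines $a$.

The initial residual is $\tilde O(A)$, and it is $O(e^{-cN})$ in the weighted norm. The remaining terms have Lipschitz constant $O(e^{-cN})$ in both norms. They contain finitely many $\omega$-derivatives, which cost only powers of $N$ on a smaller complex neighborhood. Finitely many iterations therefore make the error negligible, and give
$$|Y|+|F|\lesssim A,\qquad|Y|_*=O(e^{-cN}).$$
The harmonics removed by $\mathsf P$ have $\mathsf d\ge M$, and $\eta^M\le\rho^{M_0}$. This proves the first part of (4.3).

*Step 2: expansion near the large breather.* Let $U^{(q)}$ be the coefficient of $e^{iq\theta_2}$, and put $\alpha=U_{l_0}(1)$. For $j\le N/10$, $U^{(1)}$ solves the homogeneous equation (4.1) up to $\tilde O(A^{9/5})$. Lemma 1(a) gives
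$$U^{(1)}=\alpha Y_1+\tilde O(A^{9/5}e^{\mu j}),\qquad j\le N/11.$$
Comparing with $S_1$ near $j=N/11$, we get $|\alpha|\asymp A$.

For $j\le5\beta N$ the weighted bound gives $U^{(q)}=\tilde O(\eta^{\min(|q|,M)})$. Also $U^{(0)}=B+\tilde O(A)$. In the equation for $U^{(q)}$, $2\le q\le m$, every term absent from (4.1) is thus $\tilde O(\eta^{q+1})$. The inverses in (4.1) have exponentially decaying kernels. Shrinking the interval slightly at each step, we obtain
$$U^{(q)}=\alpha^qY_q+\tilde O(\eta^qA^{2/3}),\qquad1\le q<m,\quad j\le J+1.$$
Hence the source in the equation for $U^{(m)}$ is $\alpha^mH_m+\tilde O(A^{m+1/2})$.

*Step 3: the radiation amplitude.* Let $U^\sharp$ consist of the harmonics of $U$ with $l_2=m$ for $j\le J$ and with $l_1=-k$ for $j>J$. At the cut, all of these except $-l_*$ are $\tilde O(\eta^{m+1})$. For $j>J$, products containing two factors with $l_1\ne0$ are $\tilde O(\eta^{2m})$. Therefore
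$$\mathsf P\mathcal T_0U^\sharp=\alpha^mH_m+\tilde O(A^{m+1/2})+O(e^{-cN})|U^\sharp|.$$
Lemma 4(c) gives $|U^\sharp|\lesssim A^m$, so both errors are $O(e^{-cN}A^m)$.

By Lemma 3(a), between the breathers $U^\sharp$ equals $\bar af+O(e^{-cN}A^m)$, where $f$ is the Jost solution of frequency $-\lambda$. Green's formula with $\varphi$ gives
$$\epsilon\,|a|\,|\mathcal W(\varphi,f)|=|\alpha|^m|\mathcal C|+O(e^{-cN}A^m),\tag{4.6}$$
where $\mathcal W$ is the Wronskian.

Between the breathers, $\varphi$ is real with Cauchy data of size $\asymp1$. The function $f$ is bounded and carries the nonzero flux $\sin\xi$, so it cannot be close to a complex multiple of $\varphi$. Thus $|\mathcal W|\asymp1$, and Lemma 5 gives $|a|\asymp A^m$.

*Step 4: balance of actions.* Multiply the equation by $\partial_{\theta_i}U$, average, and sum over $j\le R$:
$$F\cdot\partial_\omega\sum_j\langle\mathcal DU\,\partial_{\theta_i}U\rangle+\epsilon\langle U_{R+1}\partial_{\theta_i}U_R\rangle=\tilde O(\rho^{M_0}).$$
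The sum is $I_i+\tilde O(A)$. Since $\zeta$ is real on nonradiating harmonics, (4.5) shows that the boundary term is $(l_*)_i\Gamma+O(e^{-cN}\rho)$. This proves (4.4).

*Step 5: matching.* We now know that $\Upsilon$ solves (2.1) up to $\tilde O(\rho^{M_0})$. For $j\ge2N$, the difference $U-\Upsilon$ therefore solves the free equation up to this error and an exponentially small linear perturbation.

By (4.5), its radiating harmonics have zero Cauchy data at $R$, and its other harmonics satisfy the decaying boundary condition. Its norm on $j\ge j_1+N$ is hence at most $e^{-cN}$ times its norm on $j\ge j_1$, plus $\tilde O(\rho^{M_0})$. Finitely many repetitions complete the proof of (4.3). ∎

### 4.3. Amplification of the internal mode

The internal mode of $S$ is amplified much faster than the breathers evolve. A lower bound on this rate is needed in Section 5.

**Lemma 6.** *There are $\Phi=E+O(e^{-cN})$ in $\mathcal X$ and $\sigma=\sigma_e+O(e^{-cN})$ such that $\Phi$ satisfies the boundary condition of $\mathcal T_\sigma$ and*
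$$\big[(\omega\cdot\partial_\theta+i\sigma)^2+\mathcal L+3U^2\big]\Phi=\tilde O(\rho),\qquad-\operatorname{Im}\sigma\ge A^{2m-1}.$$
*For $j\ge R/4$, $\Phi$ is a sum of outgoing plane waves in the harmonics $\pm l_*$, up to $\tilde O(\rho)$.*

**Proof.** Lemma 4(b) and the contraction principle solve the projected equation, with $\Phi-E=\tilde O(e^{-\mu_eN})$. The weighted estimate gives $|\Phi|_*\lesssim\eta^{-1}$, so the discarded terms are $\tilde O(\eta^{M-1})$. For $j\ge R/8$ the potential is $\tilde O(\rho)$, which gives the last assertion.

For $j\le N/2$, the coefficients $\Phi^{(\pm1)}$ solve the equation of Lemma 1(a), or its conjugate, with source $\tilde O(A^{1/2})$. Put $\alpha'=\Phi_{l_0}(1)$. Comparison with $E_1$ near $j=N/3$ gives
$$|\alpha'|\ge N^{-C}e^{-\mu_eN}\ge A^{1/10}.$$
The harmonic $-l_0$ decays at a rate greater than $\mu$. Hence, for $j\le5\beta N$,
$$\Phi^{(1)}=\alpha'Y_1'+\tilde O(A^{1/3}),\qquad\Phi^{(-1)}=\tilde O(A^{1/3}).$$

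On this interval the weighted bound reads $\Phi^{(q)}=\tilde O(\eta^{|q|-1})$ for $1\le|q|\le M$, and $\Phi^{(0)}=\tilde O(1)$. The induction of Step 2 then gives, for $1\le q<m$,
$$\Phi^{(q)}=\alpha'\alpha^{q-1}Y_q'+\tilde O(\eta^{q-1}A^{1/3}),\qquad\Phi^{(-q)}=\tilde O(\eta^{q-1}A^{1/3}).$$
For $j>J$ the $\theta_1$-dependent part of the potential contributes $\tilde O(\eta^m)$. Step 3, with $\mathcal C'$ in place of $\mathcal C$, yields
$$|\Phi_{-l_*}(R)|\asymp|\alpha'|A^{m-1},\qquad|\Phi_{l_*}(R)|\lesssim A^{m-3/4}.$$

Finally, pair the projected equation with $\bar\Phi$ and take the imaginary part:
$$2\operatorname{Im}\sigma\sum_l(l\cdot\omega+\operatorname{Re}\sigma)\|\Phi_l\|^2=\epsilon\sum_l\operatorname{Im}\zeta(l\cdot\omega+\sigma)\,|\Phi_l(R)|^2.$$
The sum on the left is $\asymp1$ by Lemma 3(c). On the right, the nonradiating harmonics contribute $o(|\operatorname{Im}\sigma|)$. The term $-l_*$ dominates the term $l_*$, and is at most $-cA^{2m-9/5}$. ∎

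### 4.4. The far field

Solve $\dot\omega=F(\omega)$, $\dot\theta=\omega$, starting from $\omega_1=\omega_*$ and $\mu=\mu_1$ at time
$$t_0=N^{-1}e^{2m\mu_1N}.$$
Since $\dot\mu\asymp e^{-2m\mu N}$,
$$\rho\asymp\Gamma\asymp(Nt)^{-1}.\tag{4.7}$$
Define $T$ by $\mu(T)=\mu_0$, so that $\log T=O(N)$.

By (4.4), $mI_1+kI_2$ is constant up to $O(e^{-cN})$. Lemma 2(b) shows that $\omega$ stays in the allowed range for $t\le4T$. It also gives
$$\omega_*-\omega_1(T)\ge c\,\epsilon\mu_0,\tag{4.8}$$
with $c$ independent of $\mu_1$.

The propagator $\mathcal U_0$ of the variational equation of this system satisfies
$$\mathcal U_0(t,t')=\tilde O(t),\qquad t\ge t'.\tag{4.9}$$
To see this, note that $F/\Gamma$ is uniformly bounded in $C^1$. If $u$ is its flow parameter, then $t-t'=\int du/\Gamma$. Since $\nabla\Gamma=\tilde O(\Gamma)$, the variation of $u$ at fixed $t$ is $\tilde O(\Gamma(t)(t-t'))=\tilde O(1)$. So variations of $\omega$ are $\tilde O(1)$, and those of $\theta$ are $\tilde O(t)$.

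Radiation emitted at time $s$ follows the ray $x=v(s)(t-s)$, where $v=\epsilon\sin\xi/\lambda$. We have
$$\dot\lambda=-\Gamma\Big(\frac{k^2}{I_1'}+\frac{m^2}{I_2'}+o(1)\Big),\qquad\frac{dv}{d\lambda}=-\cot\xi+O(\epsilon)>0.$$
Hence $-\dot v\ge c_*\Gamma$, where $c_*>0$ depends only on $n,k,\Theta_0$. Later waves are slower, so the rays do not cross. Their Jacobian
$$\mathcal J=v(s)+|\dot v(s)|(t-s)$$
is at least $v/2$ for $t\ge s/2$, by (4.7).

In the coordinates $(s,t)$, write $f\in\mathcal S^r$ if $(s\partial_s)^i(t\partial_t)^{i'}f=\tilde O(t^{-r})$ for all $i,i'$. Both $s\mathcal J/t$ and its reciprocal belong to $\mathcal S^0$. Consequently, derivatives in the original variables $(t,x)$ map $\mathcal S^r$ to $\mathcal S^{r+1}$. The phase
$$\Theta=\psi(s)+\lambda(s)(t-s)+\xi(s)x$$
has gradient $(\lambda(s),\xi(s))$.

Insert $U^{\rm far}=\sum_qb_qe^{iq\Theta}$ into (2.1). Expand the lattice shifts by Taylor's formula, keeping enough terms and harmonics to make the remainders negligible. The equations are
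$$2i\lambda\big(\partial_t+v\partial_x+\tfrac12v_x\big)b_1+3|b_1|^2b_1=\mathcal R_1,\qquad\big(\Omega(q\xi)^2-q^2\lambda^2\big)b_q=\mathcal R_q\quad(|q|\ge3).$$
If all $b_q\in\mathcal S^{|q|/2}$, then $\mathcal R_1\in\mathcal S^{5/2}$ and $\mathcal R_q\in\mathcal S^{|q|/2}$. At $x=0$ we prescribe $b_1=a(\omega(t))$, smoothly switched on between $2t_0$ and $3t_0$.

Along a ray, $\mathsf b=(\mathcal J/v)^{1/2}b_1$ satisfies
$$2i\lambda\,\partial_t\mathsf b+3(v/\mathcal J)|\mathsf b|^2\mathsf b=(\mathcal J/v)^{1/2}\mathcal R_1.$$
When $\mathcal R_1=0$, the modulus of $\mathsf b$ is constant. Since $s\Gamma(s)=O(1/N)$, we have $\mathcal J\ge c_*\Gamma(s)t$ for large $N$, and thus
$$|b_1|^2\le\frac{1}{c_*t}.\tag{4.10}$$
The phase rotation is therefore $O(N)$. After it is factored out, the linearized equation is triangular in modulus and phase, and its propagator is $O(N)$.

Now iterate, evaluating the right sides at the previous approximation. Measure differences of $b_1$ in $\mathcal S^{1/2}$, and differences of the other $b_q$ in $\mathcal S^1$. The corresponding differences of $\mathcal R_1$ and $\mathcal R_q$ lie in $\mathcal S^2$ and $\mathcal S^{3/2}$. Each step thus gains a factor $\tilde O(t_0^{-1/2})$, and finitely many steps make the residual negligible.

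For $t\ge t_1:=4t_0$, the Taylor expansion of $U^{\rm far}$ at $x=0$ has the form (4.2). The recursion defining (4.2) then gives $U^{\rm far}-\Upsilon=\tilde O(t^{-M_0})$ on $0\le j\le R+1$.

Define $x^{\rm ap}=U(\omega(t),\theta(t))$ for $j\le R$, and $x^{\rm ap}=U^{\rm far}$ for $j>R$. Then
$$\big\|\ddot x^{\rm ap}+\mathcal Lx^{\rm ap}+(x^{\rm ap})^3\big\|_{\ell^2}\lesssim t^{-M_0},\qquad t_1\le t\le T.\tag{4.11}$$

Finally, let $W$ be $3(U^{\rm far})^2$ times a smooth cutoff in $s/t$ and $t/T$. The cutoff equals $1$ for $t\ge3s/4$, $t\le T$, and vanishes for $t\le3s/5$ or $t\ge2T$. This defines $W$ on all of $\mathbb R\times\mathbb Z$, and
$$W=\sum_{q\text{ even}}W_qe^{iq\Theta},\qquad W_q\in\mathcal S^{\max(1,|q|/2)},\qquad|W|,\,|W_0|\le C_0/t.\tag{4.12}$$
By (4.10), $C_0$ depends only on $n,k,\Theta_0$. We fix $K=\lceil2C_0\rceil+20$.

## 5. Justification of the approximate solution

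The linearized equation has growing modes, so we do not solve a Cauchy problem for the error. Instead we construct a right inverse by duality.

### 5.1. Preliminary estimates in the far field

Let $\bar t$ be a smooth nondecreasing function equal to $t$ for $t\ge t_0$ and to $t_0/2$ for $t\le0$. For $|r|\le10$ put
$$\|f\|_r=\|\bar t^{\,r-K}f\|_{L^2(\mathbb R;\ell^2)}.$$
Let $\mathcal G$ be the forward solution operator of $\partial_t^2+\mathcal L+W$ on $\mathbb Z$. For sources supported in $t\ge0$, the energy inequality, (4.12) and Hardy's inequality give
$$\|\mathcal Gf\|_{r-1}+\|\partial_t\mathcal Gf\|_{r-1}\le C\|f\|_r.\tag{5.1}$$
The same bound holds with $W_0$ in place of $W$, and with a Dirichlet condition at $j=R$.

We use Fourier multipliers $\mathsf p(\tau,\xi)$ all of whose derivatives are $\tilde O(1)$. They are $\tilde O(1)$ in the norms above, and the tails they create at negative times are negligible. By nonstationary phase, $\mathsf p_1W_qe^{iq\Theta}\mathsf p_2$ is negligible whenever $\operatorname{supp}\mathsf p_1$ is at distance at least $N^{-C}$ from $\operatorname{supp}\mathsf p_2+q\operatorname{ran}\nabla\Theta$. Cutoffs in $t$ and $j$ are built from a compactly supported bump whose Fourier transform is $O(e^{-|\xi|^{1/2}})$.

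Let $\Sigma=\{\tau^2=\Omega(\xi)^2\}$, and let $\Sigma_-=\Sigma\cap\{\tau\sin\xi\le0\}$ be the part not moving to the right. Let $\kappa=(\lambda_*,\xi_*)$ be the initial value of $(\lambda,\xi)$. Choose $\delta_0$, depending only on $\Theta_0$, so that $\Sigma_-$ is at distance at least $20\delta_0$ from the odd multiples of $\kappa$.

The identity
$$\Omega(\xi)+\Omega(2\xi_*-\xi)-2\Omega(\xi_*)=2\epsilon\cos\xi_*\,\big(\cos(\xi-\xi_*)-1\big)+O(\epsilon^2)$$
implies the following property, with $\delta_1>0$ independent of $\mu_0$ and $\mu_1$.

**(NR)** A point of $\Sigma$ at distance at least $\delta_0/2$ from $\pm\kappa$, shifted by a nonzero even multiple of $\kappa$, is at distance at least $\delta_1$ from $\Sigma$.

We take $\mu_0$ so small that $|\nabla\Theta-\kappa|\le\min(\delta_0,\delta_1)/(100M)$.

**Lemma 7.** *Let $w=\mathcal Gf$, with $f$ supported in $t_0\le t\le2T$.*

*(a) Suppose that $\mathsf p$ vanishes within $\delta_0$ of $\pm\kappa$, and that $\mathsf p'=1$ within $\delta_0$ of $\operatorname{supp}\mathsf p+2\mathbb Z\kappa$. Then*
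$$\|\mathsf pw\|_r\lesssim\|\mathsf pf\|_{r+1}+\|\mathsf p'f\|_r+\|\mathsf p'w\|_{r-1}+\|w\|_{r-6}.$$

*(b) Let $N^{-C}\le\gamma\le\delta_0$, and let $\mathsf p=1$ within $2\gamma$ of $\Sigma_-$. If $f$ vanishes for $j\le j_0+N^{7/2}\gamma^{-3}$, then $\|(w,\dot w)_{j_0}\|_r\lesssim\|\mathsf pw\|_r$, up to a negligible multiple of $\|f\|_0$.*

**Proof.** (a) Split $\mathsf p$ into a part supported within $\delta_1/4$ of $\Sigma$ and a part supported away from $\Sigma$. On the second part, divide by the symbol of $\partial_t^2+\mathcal L$. The term $Ww$ then gains a factor $t^{-1}$.

On the first part, apply (5.1) to
$$(\partial_t^2+\mathcal L+W_0)\mathsf pw=\mathsf pf+[W_0,\mathsf p]w-\sum_{q\ne0}\mathsf pW_qe^{iq\Theta}w.$$
The commutator is $\tilde O(t^{-2})$, and the terms with $|q|>12$ are $\tilde O(t^{-7})$. By (NR), the remaining terms involve $w$ only away from $\Sigma$, where the elliptic estimate has already gained $t^{-1}$. All frequencies used lie in the set where $\mathsf p'=1$.

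(b) Put $\ell=N^2\gamma^{-3}$ and $\varrho_j=(1+e^{(j-j_0)/\ell})^{-1}$. This weight is negligible on the support of $f$. The energy density $\frac12(\dot w_j^2+w_j(\mathcal Lw)_j)$ has flux
$$\mathcal F_j(w)=\tfrac\epsilon2(\dot w_jw_{j+1}-w_j\dot w_{j+1}).$$
Multiply the local energy identity by $\bar t^{\,2r-2K}\varrho_j$, sum, and integrate. The derivative of the time weight absorbs the contribution of $W$. With $u=|\nabla\varrho|^{1/2}\bar t^{\,r-K}w$, we obtain, up to negligible terms,
$$\int\sum_j\mathcal F_j(u)\,dt\le C\ell^{-1}\|u\|_{H^1}^2,\qquad\|(\partial_t^2+\mathcal L)u\|_{L^2}\le C\ell^{-1}\|u\|_{H^1}.$$

The flux integral is $\epsilon\int\tau\sin\xi\,|\hat u|^2$. Its symbol is at least $c\gamma$ at points within $\gamma/4$ of $\Sigma$ and farther than $\gamma$ from $\Sigma_-$. The part of $u$ farther than $\gamma/4$ from $\Sigma$ is $O((\ell\gamma)^{-1})\|u\|_{H^1}$. The part within $\gamma$ of $\Sigma_-$ is bounded by $C\|\mathsf pw\|_r$, because the transform of $|\nabla\varrho|^{1/2}$ decays like $e^{-c\ell|\xi|}$. Thus
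$$c\gamma\|u\|_{H^1}^2\le C\big(\ell^{-1}+(\ell\gamma)^{-2}\big)\|u\|_{H^1}^2+C\|\mathsf pw\|_r^2,$$
and the first term on the right is absorbed. ∎

The next lemma says that the far field reflects almost nothing.

**Lemma 8.** *Let $u$ vanish for $t\le t_0$ and solve $(\partial_t^2+\mathcal L+W)u=g$ for $j>R$. Then, for every $p$ and all large $N$,*
$$\|\mathbf 1_{j>R}u\|_{-1/2}\lesssim\|u_R\|_0+\|g\|_{1/2},$$
$$\|u_{R+1}-\zeta(D_t)u_R\|_0\le N^{-p}\|u_R\|_0+N^C\|g\|_{1/2}.$$

**Proof.** We start from a Kato smoothing estimate. For $0<\gamma\le2$,
$$\int_{|\zeta^2-1|\le\gamma}(1+\tau^2)\Big|\sum_{j\ge1}\zeta(\tau)^jf_j\Big|^2d\tau\le C\gamma\|f\|_{\ell^2}^2.\tag{5.2}$$
In the band this follows from Parseval's identity and $|d\tau|\le C|\sin\xi|\,d\xi$. Outside the band it follows from the Cauchy–Schwarz inequality, using $|d\tau|\le C(1-\zeta^2)|d\zeta|$ near the edges and $\zeta=O(\tau^{-2})$ at infinity.

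Inequality (5.2) bounds the trace at $R+1$ of a free Dirichlet solution by the $L^1_t\ell^2$ norm of its source. By duality, it also bounds the $L^\infty_t\ell^2$ norm of the free wave $u_j^0=\zeta(D_t)^{j-R}h$ by $\|h\|_{L^2}$.

Decompose time dyadically and use causality and (5.1). This gives $\|u^0\|_{-1/2}\le C\|h\|_0$. It also shows that the Dirichlet solution with potential $W$ and source $f$ has trace of norm at most $C\|f\|_{1/2}$.

Take $h=u_R$. Then $u-u^0$ is the Dirichlet solution with source $g-Wu^0$, and its trace is the boundary defect. This proves the first estimate, and the second with $C$ in place of $N^{-p}$.

To improve the constant, take $\gamma=N^{-2p-2}$ and split $h$ by smooth frequency cutoffs into three parts.

1. *Near the edges*, where $|\zeta^2-1|\le2\gamma$, (5.2) gains the factor $\gamma^{1/2}$.
2. *Outside the band and away from the edges*, $\|u^0\|_0\lesssim\|h\|_0$. Hence $\|Wu^0\|_{1/2}\lesssim t_0^{-1/2}\|h\|_0$.
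3. *Inside the band and away from the edges*, $u^0$ has spectrum on $\Sigma$ at distance at least $c\gamma$ from $\Sigma_-$.

For the third part, let $\chi$ cut off to $j\le N^{C'}$, with $C'$ large, and put $f=(1-\chi)Wu^0$. Let $\mathsf p$ be supported within a small multiple of $\gamma$ of $\Sigma_-$ and equal to $1$ on half that neighborhood. By (NR), $\mathsf pf$ is negligible.

Lemma 7, with $\mathsf p'=1$, bounds $\mathcal Gf$ at the sites $R$ and $R+1$ by $\tilde O(\|f\|_0)=\tilde O(t_0^{-1/2}\|h\|_0)$. The same bound holds for $\|\chi Wu^0\|_{1/2}$. Thus $u^0-\mathcal Gf$ solves the exterior problem with exponentially small errors, and its boundary defect is exponentially small. The estimate already proved handles the remainder. ∎

### 5.2. The a priori estimate

Let $P=\partial_t^2+\mathcal L+3(x^{\rm ap})^2$ on $[t_1,T]$.

**Proposition 3.** *Every real $w\in C_c^\infty((t_1,T);\ell^2)$ satisfies $\|w\|_{-3}\lesssim\|Pw\|_1$.*

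**Proof.** Put $g=Pw$. Outside $[t_1,T]$, extend the potential of $P$ by $V_1+V_2+W$, keeping $\omega$ constant outside $[t_0,4T]$.

*Step 1: modulation.* Let $\mathbf U=(U,\mathcal DU)$ and $\boldsymbol\Phi=(\Phi,(\omega\cdot\partial_\theta+i\sigma)\Phi)$. Let $\mathbf Z$ be the frame formed by $\partial_{\theta_i}\mathbf U$, $\partial_{\omega_i}\mathbf U$, $\boldsymbol\Phi$ and $\bar{\boldsymbol\Phi}$. It is exponentially close to $\mathbf Z^0$.

Define $\mathsf c=(\mathsf c_0,\mathsf c_e,\bar{\mathsf c}_e)$, with $\mathsf c_0\in\mathbb R^4$, by $\Pi(\mathbf w-\mathbf Z\mathsf c)=0$. Let $\mathcal A(t)$ consist of the matrix of the variational equation in (4.9) and the entries $i\sigma$ and $-i\bar\sigma$. Put $\mathsf z=\dot{\mathsf c}-\mathcal A\mathsf c$. Differentiating (4.3) and using Lemma 6, we find
$$\mathbf P(\mathbf Z\mathsf c)=\mathbf Z\mathsf z+\mathbf r,\qquad|\mathbf r|\lesssim t^{-M_0}|\mathsf c_0|+t^{-1}|\mathsf c_e|.$$

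By (4.9) and Hardy's inequality, $\|\mathsf c_0\|_{-2}\lesssim\|\mathsf z\|_0$. By Lemma 6 and (4.7), $-\operatorname{Im}\sigma\ge t^{-1+1/(3m)}$. Multiply the equation for $\mathsf c_e$ by $t^{-2K-1+1/(3m)}\bar{\mathsf c}_e$, take the real part, and integrate. Since $\mathsf c_e$ vanishes at both ends,
$$\|\mathsf c_e\|_{-1+1/(3m)}\le C\|\mathsf z\|_0.$$
Therefore
$$\|\mathsf c\|_{-2}\lesssim\|\mathsf z\|_0,\qquad\|\mathbf r\|_0\le e^{-cN}\|\mathsf z\|_0.\tag{5.3}$$

*Step 2: radiation carried by the frame.* Let $\chi_j$ equal $1$ for $j\le R/2$ and $0$ for $j\ge3R/4$. Let $\mathcal U$ be the propagator of $\mathcal A$, and let $\chi_R$ be a bump of width $R$ and integral one. Put
$$\mathsf c^\flat(t)=\int\chi_R(t-t')\,\mathcal U(t,t')\mathsf c(t')\,dt'.$$
Duhamel's formula gives $\|\mathsf c-\mathsf c^\flat\|_0\lesssim\|\mathsf z\|_0$.

On the support of $\nabla\chi$, replace the position components $Z$ of the frame by the derivatives of $\Upsilon$ and by the plane waves of Lemma 6. Call the result $Z^\flat$, and set
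$$f=[\mathcal L,\chi]Z^\flat\mathsf c^\flat,\qquad w^o=\mathcal Gf.$$
The frame is exponentially small on the support of $\nabla\chi$. So (4.3), Lemma 6 and Step 1 give
$$\|f-[\mathcal L,\chi]Z\mathsf c\|_0\le e^{-cN}\|\mathsf z\|_0,\qquad\|f\|_{-2}+\|w^o\|_{-3}\lesssim\|\mathsf z\|_0.$$

For fixed $t'$, expand the slowly varying factors in $f$ in powers of $t-t'$. Up to a negligible error, the integrand is a finite sum of plane waves multiplied by polynomials and by bumps of width $R$. Thus $f$ is negligible outside the $\delta_0$-neighborhood of the odd multiples of $\kappa$.

For $i=1,\dots,4$, let $\mathsf p_i$ vanish within $3i\delta_0$ of these points and equal $1$ beyond $(3i+1)\delta_0$. Put $\mathsf p_0=1$. Lemma 7(a), with $\mathsf p=\mathsf p_i$ and $\mathsf p'=\mathsf p_{i-1}$, gives successively $\|\mathsf p_iw^o\|_{i-3}\lesssim\|\mathsf z\|_0$. Lemma 7(b), with $\mathsf p=\mathsf p_4$, $\gamma=\delta_0$ and $r=1$, then yields
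$$\|\mathbf 1_{|j|\le R/4}\mathbf w^o\|_0\lesssim t_0^{-1}\|\mathsf z\|_0.\tag{5.4}$$

*Step 3: the remainder.* Put $\tilde{\mathbf w}=\mathbf w-\chi\mathbf Z\mathsf c+\mathbf w^o$ on $j\ge0$. The potential of $P$ equals $W$ for $j>R$, and it equals $W+\tilde O(t^{-M_0})$ for $j\ge R/8$. By (5.3) and (5.4),
$$\mathbf P\tilde{\mathbf w}=(0,g)-\chi\mathbf Z\mathsf z+\mathbf e,\qquad\|\mathbf e\|_0+\|\Pi\tilde{\mathbf w}\|_0\le e^{-cN}\|\mathsf z\|_0,$$
where $\mathbf e$ is supported in $j\le R$.

Proposition 1 holds for $\mathbf P$ in the norm $\|\cdot\|_0$. To see this, use a quadratic partition of unity in time with intervals of length $N^{C'}$, and freeze the frequencies on each interval. The resulting errors in the potential and in $\Pi$ are exponentially small.

The kernel $\check\zeta$ of $\zeta(D_t)$ is causal. Since $\zeta\in H^s$ for all $s<1$, it satisfies $\int(1+|t|)^{1/4}|\check\zeta|\,dt<\infty$. The commutators with the partition and with the weight are thus $O(N^{-C'/4})$, and they are absorbed for large $C'$.

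Lemma 8, with $p$ large, absorbs the boundary defect. We conclude that
$$\|\mathbf 1_{j\le R}\tilde{\mathbf w}\|_0\lesssim\|g\|_{1/2}+\|\mathsf z\|_0.$$

On the other hand, (3.1) remains valid for $\mathbf P$. Apply it to $\mathbf w-\chi\mathbf Z\mathsf c$, on which $\Pi$ vanishes identically. Since $\Pi\mathbf Z$ is invertible,
$$\|\mathsf z\|_0\le C\|g\|_0+e^{-cN}\big(\|\mathbf 1_{j\le R}\tilde{\mathbf w}\|_0+\|\mathsf z\|_0\big).$$
The last two inequalities bound $\mathsf z$ and $\mathbf 1_{j\le R}\tilde{\mathbf w}$ by $\tilde O(\|g\|_{1/2})$. Lemma 8 bounds $\tilde w$ for $j>R$. Steps 1 and 2 bound the other two parts of $w$ in $\|\cdot\|_{-3}$. ∎

### 5.3. Proof of Theorem 1

The operator $P$ is symmetric. By Proposition 3, the functional $Pw\mapsto\int\sum_jf_jw_j\,dt$ is bounded in the norm $\|\cdot\|_1$ whenever $t^{K+3}f\in L^2$. The Riesz theorem gives a linear map $f\mapsto y$ with $Py=f$ on $(t_1,T)$ and
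$$\|t^{K-1}y\|_{L^2\ell^2}\lesssim\|t^{K+3}f\|_{L^2\ell^2}.$$
By the equation, the left side can be replaced by $[y]:=\|t^{K-1}y\|_{H^2\ell^2}$. This norm also controls $\sup_tt^{K-1}\|\mathbf y(t)\|_{\ell^2}$.

The function $x^{\rm ap}+y$ solves (2.1) if
$$Py=-\mathrm{Res}-3x^{\rm ap}y^2-y^3,$$
where $\mathrm{Res}$ is the residual in (4.11). Since $M_0=K+10$, the residual contributes $\tilde O(t_0^{-6})$ to $[y]$. On the ball $[y]\le1$, the nonlinear terms have Lipschitz constant $\tilde O(t_0^{5-K})$. Both quantities are exponentially small in $N$. The contraction principle gives an exact real solution with
$$\|\mathbf x(t)-\mathbf x^{\rm ap}(t)\|_{\ell^2}\le Ct^{1-K},\qquad t_1\le t\le T.$$

Extend this solution evenly to $\mathbb Z$. By (4.7), $\omega(t_1)-\omega(t_0)=O(1/N)$, and the far field at time $t_1$ has squared norm $O(1/N)$. By (2.3),
$$\inf_\theta\|\mathbf x(t_1)-\mathbf B(\theta;\omega_*)\|_{\ell^2}\le C\sqrt{\epsilon\mu_1}+o(1)\qquad(N\to\infty),$$
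with $C$ independent of $\mu_1$. Choosing first $\mu_1$ small and then $N$ large makes this less than $\delta$.

At time $T$ the far field is $O(T^{-1/2})$ in $\ell^\infty$. Up to $o(1)$ in $\ell^\infty$, $x(T)$ is therefore the sum of $B(\cdot\,;\omega_1(T))$ and two copies of $S$ with $\mu=\mu_0$, centered at $\pm N$. Decreasing $T$ by less than one period, we may assume that $\cos\theta_2(T)=1$. The two copies then have height at least $\sqrt\epsilon\,\mu_0$, at sites where every single-site breather is exponentially small.

Together with (4.8), this proves the theorem, with $d$ a small multiple of $\epsilon\mu_0$, after moving the time origin to $t_1$. ∎

## 6. Consequences for the stability of breathers

**1. Asymptotic stability.** The frequencies in Theorem 1 satisfy the nonresonance condition of [8], which excludes only neighborhoods of $1,\frac12,\frac13,\dots$. Hence the asymptotic stability theorem of [8] cannot be extended to the quartic potential in the energy space. Some hypothesis on the potential near the origin is necessary.

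**2. Long-time stability.** At these frequencies, no stability estimate valid for all times can have an error that tends to zero with the initial $\ell^2$ distance. In particular, no continuous conserved functional is coercive around the breather. There is no conflict with the finite-time results [5, 6, 7], since our time $T$ is exponentially large in $N$.

**3. Scope of the result.** The instability intervals have length of order $\epsilon/k$, and $\epsilon_0$ depends on $n/k$. We make no claim about the remaining frequencies. The unstable orbits are specially constructed, and we do not prove that they are typical. The perturbations are small in $\ell^2$ but not in spatially weighted norms, so stability under weighted perturbations is not decided here.

## References

1. D. Pelinovsky, T. Penati, S. Paleari, *Approximation of small-amplitude weakly coupled oscillators with discrete nonlinear Schrödinger equations*, arXiv:1509.06389.
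2. R. S. MacKay, S. Aubry, *Proof of existence of breathers for time-reversible or Hamiltonian networks of weakly coupled oscillators*, Nonlinearity 7 (1994), 1623–1643.
3. S. Aubry, *Breathers in nonlinear lattices: existence, linear stability and quantization*, Physica D 103 (1997), 201–250.
4. R. S. MacKay, J.-A. Sepulchre, *Stability of discrete breathers*, Physica D 119 (1998), 148–162.
5. D. Bambusi, *Exponential stability of breathers in Hamiltonian networks of weakly coupled oscillators*, Nonlinearity 9 (1996), 433–457.
6. S. Paleari, T. Penati, *Long time stability of small amplitude breathers in a mixed FPU-KG model*, arXiv:1405.7841.
7. D. Pelinovsky, T. Penati, S. Paleari, *Existence and stability of Klein–Gordon breathers in the small-amplitude limit*, in Mathematics of Wave Phenomena, Birkhäuser, 2020.
8. D. Bambusi, *Asymptotic stability of breathers in some Hamiltonian networks of weakly coupled oscillators*, Comm. Math. Phys. 324 (2013), 515–547.
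9. I. M. Sigal, *Non-linear wave and Schrödinger equations I. Instability of periodic and quasiperiodic solutions*, Comm. Math. Phys. 153 (1993), 297–320.
10. S. Flach, *Conditions on the existence of localized excitations in nonlinear discrete systems*, Phys. Rev. E 50 (1994), 3134.
11. A. Soffer, M. I. Weinstein, *Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations*, Invent. Math. 136 (1999), 9–74.
12. M. Johansson, S. Aubry, *Growth and decay of discrete nonlinear Schrödinger breathers interacting with internal modes or standing-wave phonons*, arXiv:nlin/0002016.
13. M. Johansson, *Decay of DNLS breathers through inelastic multiphonon scattering*, arXiv:nlin/0012064.
14. J. Cuevas-Maraver, P. G. Kevrekidis, D. Pelinovsky, *Nonlinear instabilities of multi-site breathers in Klein–Gordon lattices*, Stud. Appl. Math. 137 (2016), 214–237.
15. Yu. S. Kivshar, D. Pelinovsky, T. Cretegny, M. Peyrard, *Internal modes of solitary waves*, Phys. Rev. Lett. 80 (1998), 5032.
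16. T. Kapitula, P. Kevrekidis, *Stability of waves in discrete systems*, Nonlinearity 14 (2001), 533–566.
17. T. Ozawa, *Long range scattering for nonlinear Schrödinger equations in one space dimension*, Comm. Math. Phys. 139 (1991), 479–493.
18. D. Pelinovsky, Yu. Stepanyants, *Convergence of Petviashvili's iteration method for numerical approximation of stationary solutions of nonlinear wave equations*, SIAM J. Numer. Anal. 42 (2004), 1110–1127.
19. D. J. Kaup, *Perturbation theory for solitons in optical fibers*, Phys. Rev. A 42 (1990), 5689.
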